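\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ep}{\epsilon}
\newcommand{\bk}{\mathbf k}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\sB}{\mathsf B}
\newcommand{\tB}{\tilde B}
\newcommand{\wt}{\mathsf t}
\newcommand{\wl}{\mathsf l}
\newcommand{\EE}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Superconductivity in the weakly attractive Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the attractive Hubbard model in three or more dimensions
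has a superconducting phase at every sufficiently weak coupling $U$, if
the Fermi surface is regular and not nested. The gauge symmetry is
spontaneously broken in an interval of temperatures of the BCS size
$\exp(-(1+o(1))/(N_FU))$, where $N_F$ is the density of states. The
interaction is on-site and the model contains no counterterms. The proof
has two parts. A fermionic renormalization group, based on an operator
bound for trees of creation operators, yields a Ginzburg--Landau
functional and fixes the modulus of the pair field. The Lee--Yang
theorem then shows that the phase is governed by a Dirichlet form, whose
transience gives long-range order.
\end{abstract}

\section{Introduction}

A main purpose of convergent expansions for many-fermion systems is to
derive the low-temperature state of a metal from its Hamiltonian. For a
short-range attraction of strength $U$, the theory of Bardeen, Cooper and
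Schrieffer \cite{BCS} predicts that the gauge symmetry breaks at a
temperature of about $e^{-1/(N_FU)}$. A proof of this was the goal of the
programme of Feldman, Magnen, Rivasseau and Trubowitz \cite{FMRT}; see
\cite{Riv} for an account. Here we give a proof for the Hubbard model in
dimension $d\ge3$.

The standard tool of the subject is a bound like that of Salmhofer and
Wieczerkowski \cite{SW}, which controls the effective action by the Gram
constant and the $L^1$ norm of the propagator. Later versions are in
\cite{PS,KMS,OS}. Together with angular sectors, such bounds control
two-dimensional models when $|U|\log\beta$ is small \cite{DR,BGM}, or at
zero temperature when pairing is suppressed \cite{FKT}. In three
dimensions the $L^1$ norm is too large; partial results are in
\cite{MR,DMR}. All these works stay in the normal phase. Rigorous work on
the other side of the transition typically uses interactions of infinite
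spatial range \cite{Mas,BP}, or starts from the BCS functional \cite{HS}.
Reflection positivity, the usual route to continuous symmetry breaking
\cite{DLS}, is not available. We know of no earlier proof of symmetry
breaking in the Hubbard model at weak coupling.

There are three obstacles. The first is that the Cooper ladder diverges
at the transition. We remove the attraction between pairs of very small
total momentum, and later restore it by the variational principle, as in
Bogoliubov's approximating Hamiltonian method (see \cite{BP}).

The second is that the remaining model must be constructed in $d\ge3$ and
with $U\log\beta$ of order one. We truncate Polchinski's equation
\cite{Pol} at a high degree and estimate the error in an algebra of
creation operators. A positivity argument shows that a tree of such
operators obeys the correct power counting up to a factor $U^{-1/3}$ per
field, which is harmless. The outcome is a Ginzburg--Landau functional.
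It fixes the local modulus of the pair field.

The third obstacle is the Goldstone mode. We do not expand in it. We use
the Lee--Yang theorem for the pairing field, due to Rayudu, Misawa, Zhao
and Takahashi \cite{RMZT}. It makes the transverse susceptibility $\chi$
in a field $r$ a Markov kernel, up to normalization. If the modulus is
fixed, it also forces the spin-wave relation $\chi^{-1}=\mathcal L+r$, with
$\mathcal L$ independent of $r$, up to a small error. So $\mathcal L$ behaves like
the generator of a random walk. We prove transience in a way that
tolerates the same small error on every scale.

Section 2 contains the statements. The fermionic expansion is in
Section 3 and the proof of long-range order in Section 4. These two
sections are linked only by Theorem \ref{GL}. Section 5 discusses what
remains open.

\section{The setup and the main result}

\subsection{The model}

Let $d\ge3$ and $\Lambda=(\mathbb Z/L\mathbb Z)^d$. With the usual
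annihilation operators $c_{x\sigma}$, put
$B_x=c_{x\downarrow}c_{x\uparrow}$ and
\[
H=\sum_{\bk,\sigma}e(\bk)c^*_{\bk\sigma}c_{\bk\sigma}-U\sum_xB_x^*B_x,
\qquad U>0 .
\]
The dispersion relation $e$ includes the chemical potential. It is a real
trigonometric polynomial, invariant under permutations and sign changes
of the coordinates. Let $\cF=\{e=0\}$ be the Fermi surface. We assume:
\begin{itemize}
\item[(F1)] $\cF\neq\emptyset$ and $\nabla e\ne0$ on $\cF$.
\item[(F2)] $\cF\cap(\cF+\bq)$ has surface measure zero for every
$\bq\ne0$ in the Brillouin torus.
\end{itemize}
For $e=-2\sum_i\cos k_i-\mu$ this holds whenever $0<|\mu|<2d$ and $\mu$ is
not a van Hove value (Appendix C). In $d=3$ the excluded values are
$0,\pm2$. By analyticity, (F2) implies
\begin{equation}\label{F3}
\mathbf v\cdot\nabla e\neq0\quad\text{a.e. on $\cF$, for every }\mathbf v\ne0,
\end{equation}
since otherwise a component of $\cF$ would be invariant under translations
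along $\mathbf v$. Put
\[
N_F=\int\frac{d\bk}{(2\pi)^d}\,\delta(e(\bk)),\qquad T_*=e^{-1/(N_FU)} .
\]
Constants $c,C>0$ depend only on $e$ and $d$. The symbol $o(1)$ refers to
$U\to0$ and is uniform in all parameters not declared to be fixed.

\subsection{Symmetry breaking}

At temperature $T=1/\beta$, the pressure in a pairing field $h$ and the
spontaneous pair amplitude are
\[
p(h)=\lim_{L\to\infty}\frac T{|\Lambda|}\log\tr e^{-\beta(H-h\sum_x(B_x+B_x^*))},
\qquad m_*=\lim_{h\downarrow0}\frac{p(h)-p(0)}{2h}.
\]

\begin{theorem}\label{main}
Let $d\ge3$ and assume (F1), (F2). There is $U_0>0$ such that for every
$0<U<U_0$ there is a nonempty open interval $I_U$ of temperatures on which
\[
m_*\ \ge\ c\,TU^{-1/2}\ >\ 0 .
\]
Moreover $T=\exp\big(-(1+o(1))/(N_FU)\big)$ for $T\in I_U$.
\end{theorem}

Here $U$ and $T$ stay fixed while $L\to\infty$ and $h\downarrow0$. So the
pressure has a kink at $h=0$, and there are translation invariant
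equilibrium states with $\omega(B_x)=m_*e^{i\alpha}$ for every $\alpha$.
Their average over $\alpha$ is gauge invariant and has off-diagonal
long-range order: $\sum_{x,y\in X}\omega(B_x^*B_y)\ge m_*^2|X|^2$ for all
finite $X$.

\subsection{The regularized model}

Fix a radial Schwartz function $\varphi_0\ge0$ on $\mathbb R^d$ with integral
one and Fourier support in the unit ball. Let $Q=T_*^{0.9}$, define
$\varphi\ge0$ on $\Lambda$ by $\hat\varphi(\bq)=\hat\varphi_0(\bq/Q)$, and put
$\tB=\varphi*B$. For $0<U'\le U$ let
\[
H^{\rm reg}=\sum e(\bk)c^*_{\bk\sigma}c_{\bk\sigma}
-U'\sum_x(B_x^*B_x-\tB_x^*\tB_x),\qquad
P(\phi)=\frac T{|\Lambda|}\log\tr e^{-\beta(H^{\rm reg}-\sum(\phi_xB_x^*+\bar\phi_xB_x))}.
\]
A long bar denotes the average over $\Lambda$. Write the quadratic Taylor
term of $P$ as $\overline{\bar\phi\,\pi\phi}$, with a Fourier multiplier
$\pi(\bq)$, and put $\tau=\pi(0)-1/U'$. Let $L_0$ be the power of two in
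$[T_*^{-10},2T_*^{-10})$.

\begin{theorem}\label{GL}
Let $U$ be small, $L=L_0$, $T_*^{1.01}\le T\le T_*^{0.99}$ and $0<U'\le U$.

(a) We have $\pi(0)=N_F\log\beta+o(1/U)$. If $\tau\le2U$, then
\[
\pi(0)-\hat\varphi(\bq)^2\pi(\bq)\ge c\min(1,\beta^2|\bq|^2).
\]

(b) There is a four-linear form $P_4$ such that for
$\|\phi\|_\infty\le TU^{0.49}$
\[
P(\phi)=P(0)+\overline{\bar\phi\,\pi\phi}-P_4(\phi,\bar\phi,\phi,\bar\phi)+O(T^2U^{2.9}).
\]
For each $i$,
$|P_4(\phi_1,\dots,\phi_4)|\le U^{-o(1)}\beta^2\,\overline{|\phi_i|}\prod_{j\ne i}\|\phi_j\|_\infty$.
There is $b\in[c\beta^2,C\beta^2]$ such that, if $\phi$ has Fourier support
in $|\bq|\le TU^{0.2}$,
\[
\big|P_4(\phi,\bar\phi,\phi,\bar\phi)-b\,\overline{|\phi|^4}\big|
\le U^{0.2-o(1)}\beta^2\|\phi\|_\infty^4 .
\]
\end{theorem}

\section{The expansion for the regularized model}

In this section the hypotheses of Theorem \ref{GL} hold. We put
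\[
\ell=1/\log\log(1/U),\qquad m_0=2\lceil U^{-1}(\log 1/U)^{-1/2}\rceil,
\qquad \Xi=\exp(\ell^{-C}).
\]
Then $\ell^{-C}m_0U=o(1)$ and $\Xi=U^{-o(1)}$, and $U^{cm_0}$ is smaller
than every power of $T_*$. Space-time is $\mathbb X=[0,\beta)\times\Lambda$,
with fields antiperiodic in time. We write $k=(k_0,\bk)$ and
$\int_k=(\beta L^d)^{-1}\sum_k$.

\subsection{Positivity and a bound for trees}

For a function $f$ on $\mathbb X$ with values in a Hilbert space let
\[
\|f\|_\cM=\max\Big\{\sup_x\|f(x)\|,\ \ell^{(d-1)/2}\sup_{R\ge1}\,\sup_{\Box}R^{-1}\|f\|_{L^2(\Box)}\Big\},
\]
where $\Box$ runs over cubes of side $R$. For a scalar operator $K$ let
$\wt(K)$ be its norm on these spaces. Translations, and multiplication by
functions of modulus at most one, have $\wt\le1$.

The next lemma rests on the fact that the top degree cancels in the
anticommutator of an odd polynomial with its adjoint. For cubic
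polynomials this fact is used in \cite{HO,Chr}.

\begin{lemma}\label{odd}
Let $a_1,\dots,a_N,b_1,\dots,b_N$ be fermionic annihilation operators, and
let $P_b$ project on the states without $b$-particles. If $F$ is a
homogeneous polynomial of odd degree, then
$\|F(a^*)\|\le\|P_b(F(a^*+b)-F(a^*))\|$.
\end{lemma}

\begin{proof}
Wick's theorem gives
$F^*F=\sum_I(-1)^{\deg F-|I|}\,\partial_IF\,(\partial_IF)^*$, where $I$ runs
over subsets of $\{1,\dots,N\}$. The term $I=\emptyset$ is negative. So
$F^*F\le\sum_{I\ne\emptyset}\partial_IF(\partial_IF)^*$. The product of
this sum with $P_b$ is $YY^*$, where $Y=P_b(F(a^*+b)-F(a^*))$.
\end{proof}

Consider a rooted tree with $n$ edges in which every vertex is a leaf or
has an odd number of children. Each vertex $v$ carries an operator $K_v$.
Each leaf carries a function $u_v$ from $\mathbb X$ to a common
finite-dimensional Hilbert space, with
$\|\langle\xi,u_v(\cdot)\rangle\|_\cM\le\gamma_v\|\xi\|$ for all $\xi$. Put
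$\Phi_v=K_va^*(u_v)$ for a leaf. Otherwise put $\Phi_v=K_v\prod_c\Phi_c$,
with the pointwise product over the children. A leaf is \emph{private} if
the range of $u_v$ is orthogonal to the ranges of all other $u_{v'}$. The
other leaves are \emph{public}.

\begin{lemma}\label{tree}
If there are $m$ public leaves, then
\[
\sup_x\|\Phi_{\rm root}(x)\|\le6^n(CU^{-1/3})^m\prod_v\wt(K_v)\prod_{\rm leaves}\gamma_v .
\]
\end{lemma}

\begin{proof}
We may assume $\wt(K_v)\le1$ and $\gamma_v\le1$. Let $m_v$ be the number of
public leaves below $v$. For inner vertices put $\theta_v=m_v-\max_cm_c$,
and let $\Theta=\sum\theta_v$. We first show by induction on $n$ that
\begin{equation}\label{theta}
\sup_x\|\Phi_{\rm root}(x)\|\le6^n2^{2\Theta/3}.
\end{equation}
This is clear for $n=0$. Number the public leaves from left to right,
placing at each vertex a child with maximal $m_c$ last. Apply Lemma
\ref{odd}, which replaces $a^*(u)$ by $a^*(u)+b(u)$, with $b(u)$ linear in
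$u$. Multiply out at the private leaves and telescope at the public ones.
In each term a nonempty set of \emph{marked} leaves carries $b(u)$. At most
one of them is public. If it is the $j$th, the public leaves before it
carry $a^*(u)+b(u)$. If there is none, put $j=1$. All other leaves carry
$a^*(u)$.

The paths from the marked leaves to the root form the \emph{skeleton}, which
determines the term. Let $n'\ge1$ be the number of edges directly below
skeleton vertices. There are at most $2^{n'}$ skeletons with given $n'$. By
our numbering, $j-1$ is at most the sum of $\theta_v$ over the skeleton.

We may restrict the term to the invariant subspace with at most $j$ public
$b$-particles and at most one for each private leaf. Let $\xi$ be a unit
vector in it. Since $\int_\Box b(u(x))^*b(u(x))dx$ is a one-body operator,
$\|b(u(\cdot))\xi\|_\cM$ is at most $\sqrt j$ for the public marked leaf
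and at most $1$ for the private ones. All factors at a vertex anticommute.
So at each skeleton vertex we can let a skeleton child act first. We bound
this child in $\|\cdot\|_\cM$ and the others by the supremum of their
operator norms.

The subtrees hanging from the skeleton obey \eqref{theta}, with a factor
$\sqrt2$ for each leaf $a^*(u)+b(u)$. Indeed such a leaf is a creation
operator after a particle-hole transformation of $b$. As
$\sqrt j\,2^{(j-1)/2}\le2\cdot2^{2(j-1)/3}$, the term is at most
$2\cdot6^{n-n'}2^{2\Theta/3}$. Since $2\sum_{n'\ge1}3^{-n'}=1$, this proves
\eqref{theta}.

A probability vector with largest entry $p$ has binary entropy at least
$2(1-p)$. So $2\theta_v\le m_v\log_2m_v-\sum_cm_c\log_2m_c$, and
$2^{2\Theta/3}\le m^{m/3}$. Now let $m_1=\lceil\log(\beta L^d)\rceil\le C/U$,
and call $v$ large if $m_v>m_1$. Subtrees without large vertices cost at
most $m_1^{1/3}$ per public leaf. At a large vertex with a large child we
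let that child act first, as above. At the other large vertices we use
$\|f\|_\cM\le e^{m_1}\sup\|f\|$. There are at most $m/m_1$ of these.
\end{proof}

The lemma applies to Gaussian integrals as follows. For a covariance $S$
with finite support in momentum space, let $\wl(S)$ be the square of the
norm of $|S|^{1/2}:L^2\to\cM$. Represent $\psi_k$ and $\bar\psi_k$ by
creation operators of two modes $a_k,a_k'$, multiplied by numbers of
modulus $|2S(k)|^{1/2}$. For suitable phases, $\int d\mu_S$ is the
expectation in the unit vector $\prod_k2^{-1/2}(1+a_k^*a_k'^*)\Omega$. The
fields are then leaves with $\gamma^2=2\wl(S)$.

\subsection{The truncated flow}

Let $A(k)=-ik_0+e(\bk)$. In Grassmann form the interaction is
$V_0=\int w(x-y)\bar B(x)B(y)$, with $\hat w=U'(1-\hat\varphi^2)$. The source
term is $\int(\phi\bar B+\bar\phi B)$; we treat $\phi,\bar\phi$ as
independent. For a functional $W$, the kernel with $m$ fermion legs and $j$
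source legs is $W_{m,j}$, and $W_m=W_{m,0}$. Kernels are antisymmetric in
the fermion legs, and their norms include a sum over the types of the
legs. Let $\Delta_S$ be the Laplacian with $\mu_S*F=e^{\Delta_S}F$, and put
$\{F,G\}_S=\Delta_S(FG)-F\Delta_SG-G\Delta_SF$.

Fix a smooth decreasing $\vartheta$ with $\vartheta=1$ on $[0,1]$ and
$\vartheta=0$ on $[2,\infty)$. We first integrate out the covariance
$(1-\vartheta(|A|^2/\ell^2))/A$, and move the source-free quadratic term into
the remaining covariance (Appendix A). The partition function becomes a
$\phi$-independent constant times $\int d\mu_{D_0}e^{W(0)}$. Here
$D_0=\vartheta(|A|^2/\ell^2)/(A+\Sigma_0)$ and $W_0=W_2=0$.

For $0\le t\le t_*=\log(\ell/T)$ let $\ep_t=\ell e^{-t}$. Note that
$t_*\le C/U$. Put $A_t=A+\Sigma_t$ and
\[
\vartheta_t=\vartheta\big(|A+\min(t,1)\Sigma_t|^2/\ep_t^2\big),\qquad D_t=\vartheta_t/A_t .
\]
Our flow is Polchinski's equation with a propagator adjusted as in
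\cite{Sal}, truncated at fermion degree $m_0$:
\begin{align}
\dot W&=\big[\Delta_{S_t}W+\tfrac12\{W,W\}_{S_t}\big]_{\le m_0}-\Delta_{S_t}W_4,\label{flow}\\
\dot\Sigma_t&=\sigma_t=\vartheta(|A_t|^2/4\ep_t^2)\,\mathcal T_t,\qquad
\text{where }\Delta_{S_t}W_4=-(\bar\psi,\mathcal T_t\psi),\label{sig}\\
S_t&=-\dot D_t-D_t^2\sigma_t=-\dot\vartheta_t/A_t+\vartheta_t(1-\vartheta_t)\sigma_t/A_t^2 .\label{S}
\end{align}
It preserves $W_0=W_2=0$, spin symmetry, and the relations
$A_t(k_0,-\bk)=A_t(k)=\overline{A_t(-k)}$. The value $A_t(k)$ stops changing
once $|A_t(k)|\ge3\ep_t$. So the \emph{shells} $\cS_t=\{|A_t|\le5\ep_t\}$
decrease with $t$.

\subsection{Two norms}

\paragraph{The smooth norm.}
A \emph{spin shift} by $p$ adds $p$ to the momenta of all up-legs and $-p$ to
those of all down-legs. It respects momentum conservation and leaves $V_0$
and the source term unchanged. Let $\ep_t^\circ=T(\ep_t/T)^{0.01}$. For any
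shift $y$ of the momenta that respects conservation, let $|y|_t$ be the
infimum of $|p|/\ep_t+|y'|_1/\ep^\circ_t$ over all decompositions of $y$
into a spin shift by $p$ and a remainder $y'$. With finite differences
$\delta_y$, put
\[
\|F\|_t'=\sum_{n=1}^{3d+1}\sup\frac{|\delta_{y_1}\cdots\delta_{y_n}F|}{|y_1|_t\cdots|y_n|_t},
\qquad\|F\|_t=\sup|F|+\|F\|'_t .
\]
For a propagator this measures differences on the scale $\ep_t$. For $s\le t$,
\begin{equation}\label{gain}
\|F\|_t'\le e^{-(t-s)/100}\|F\|'_s .
\end{equation}

\paragraph{The diagram norm.}
A \emph{diagram} is a tree whose vertices are translation invariant kernels
$v$, with an even number $m_v$ of fermion legs and any number of source
legs. Its edges are convolution operators $K$. Some of the remaining legs
are paired by covariances $S$, the loop lines. Its \emph{weight} is
\[
\prod_{\rm vertices}6^{m_v}\|v\|_{L^1}\prod_{\rm edges}\wt(K)\prod_{\rm loops}2\wl(S).
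\]
Here $\|v\|_{L^1}$ is the total variation in position space with one point
fixed. Let $|F|_t$ be the infimum of the total weight of finite sums of
diagrams that equal $F$ when all fermion momenta are in $\cS_t$. This
seminorm decreases with $t$. It dominates $|F|$ on the shell, because
$\sup|K|\le\wt(K)$ and $\int_k|S|\le\wl(S)$.

Take a smooth partition of unity $\zeta_\alpha(\bk)$ adapted to overlapping
cubes of side comparable to $\ell$, called \emph{sectors}. For a quartic
kernel define $|F|^{\rm sec}_t$ like $|F|_t$, but confine each leg to one
sector and take the maximum over the four sectors. Then
$|F|^{\rm sec}_t\le|F|_t\le\ell^{-C}|F|_t^{\rm sec}$.

\paragraph{The a priori bounds.}
Regard $\Sigma(\pi T,\cdot)$ as an operator on $\ell^2(\Lambda)$. Let
$[\Sigma]$ be the supremum of the norms of its commutators with
$1$-Lipschitz functions on $\Lambda$. Let
$\eta_t=\sup_{s\le t}\|\Sigma_s\|_s'/\ep_s$; this bounds the Lipschitz
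constant of $\Sigma_t$. Until Lemma \ref{close} we assume that up to the
time considered
\begin{equation}\tag{H}
\eta_t\le\eta_*,\qquad[\Sigma_t]\le\eta_*,\qquad\|W_4\|_t\le U/\ell,\qquad|W_4|_t^{\rm sec}\le C_1U .
\end{equation}
The small constant $\eta_*$ and the large constant $C_1$ will be fixed below.

By symmetry $|\Im A_t+k_0|\le\eta_t|k_0|$. Hence $D_{t_*}=0$. At most
$C\ell^{1-d}$ sectors meet the shell. On each of them some derivative
$\partial_ie$ is bounded away from zero, and the difference quotients of
$\Re A_t$ in this direction are $\partial_ie+O(\eta_t+\ell)$. This has two
consequences for $T\le\ep\le\ell$. Over one sector, the
$(k_0,k_i)$-sections of $\{|A_t|\le C\ep\}$ have measure at most $C\ep^2$.
And for fixed Lipschitz $F$ of compact support,
\begin{equation}\label{dos}
\int_kF(A_t/\ep)=N_FT\sum_{k_0}\int d\xi\,F\big((\xi-ik_0)/\ep\big)+O\big((\eta_t+\ell)\ep^2\big).
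\end{equation}

We also use Jackson's decomposition. Suppose $|S|\le a$ and
$|\delta_p^2S|\le aR^2|p|^2$. Then
\begin{equation}\label{jack}
S=\sum_{j\ge0}S^{(j)},\qquad\sup|S^{(j)}|\le Ca4^{-j},\qquad
S^{(j)}\text{ has range }2^jR\text{ in position space}.
\end{equation}
To see this, multiply the kernel by even smooth cutoffs at distances $2^jR$.

\begin{lemma}\label{lines}
Equations \eqref{sig}, \eqref{S} determine $\sigma_t$ and $S_t$, and
\[
\|\sigma_t\|_t\le C\ep_t\|W_4\|_t,\quad\|S_t\|_t\le C/\ep_t,\quad
\wt(\zeta_\alpha S_t)\le C/\ep_t,\quad\wl(\zeta_\alpha S_t)\le C\ep_t\ell^{d-1}.
\]
\end{lemma}

\begin{proof}
Write $\ep=\ep_t$. By \eqref{S}, $S_t$ is the sum of
\begin{equation}\label{lead}
-2\ep^{-2}\vartheta'(|A_t|^2/\ep^2)\,\overline{A_t}
\end{equation}
and a real-linear function of $\sigma_t$ of norm $C\ep^{-2}$. For $t\le1$
there is a further term of norm $\ell^{-C}U$. The bounds in $\|\cdot\|_t$
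come from the chain rule and (H). The support has measure $C\ep^2$. So
\eqref{sig} is a contraction for $\sigma_t$, which gives the first two bounds.

Suppose $f$ has Fourier support in $\{|A_t|\le C\ep\}$, within distance
$C\ell$ of one sector. Then
\begin{equation}\label{trace}
\|f\|_\cM\le C\ep\,\ell^{(d-1)/2}\|f\|_{L^2}.
\end{equation}
For the supremum this is Cauchy--Schwarz. For the cubes, use Cauchy--Schwarz
in $(k_0,k_i)$ and Plancherel in the other variables $\mathbf x_\perp$. This
gives $\sum_{\mathbf x_\perp}\|f(x)\|^2\le C\ep^2\|f\|^2_{L^2}$ for all
$(x_0,x_i)$. The bound on $\wl$ follows.

Now let $\|f\|_\cM\le1$ and $f'=\zeta_\alpha S_tf$. By \eqref{jack},
$\|f'\|_{L^2(\Box)}\le C\ep^{-1}\ell^{(1-d)/2}R$ for cubes of side
$R\ge1/\ep$. For a smaller cube or a point, multiply $f'$ by a rapidly
decaying window of width $1/\ep$, which is at least one there and has
Fourier support in $|p|\le\ep$. The product has $L^2$ norm at most
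$C\ep^{-2}\ell^{(1-d)/2}$, and \eqref{trace} applies to it.
\end{proof}

\subsection{Power counting}

\begin{lemma}\label{power}
Let $\mathsf N$ be $\|\cdot\|_t$ or $|\cdot|_t$. For $n,j\ge0$,
\[
\mathsf N(W_{2n+2,j})\le\Xi^j\ep_t^{1-n-j}(\ell^{-C}U)^n .
\]
For $j\ge3$, $\mathsf N(W_{0,j})\le\Xi^j\ep_t^{2-j}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lines} there is $a=\ell^{-C}$ with the following property. The
operation $\Delta_{S_t}$ on a kernel of degree $m$ costs $am^2\ep_t$, and
$\{\cdot,\cdot\}_{S_t}$ on kernels of degrees $m,m'$ costs $amm'/\ep_t$. For
the smooth norm, a spin shift is applied to the loop momentum too.

Put $x_n=\ep_t^{n-1}\mathsf N(W_{2n+2})$. In integrated form, \eqref{flow}
gives for $n\ge2$, after enlarging $a$,
\[
\dot x_n\le-(n-1)x_n+an^2x_{n+1}+a\sum_{n_1+n_2=n}n_1n_2x_{n_1}x_{n_2}.
\]
Let $K=C'a$ with $C'$ large, and let $\lambda=\ell^{-C}U$ with $C$ large. We
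claim $x_n\le K^{-1}\lambda^nn^{-3}$. This holds for $n=1$ by (H), and at
$t=0$ by Appendix A. Under this bound the last two terms are at most
$(an^2\lambda+Can/K)K^{-1}\lambda^nn^{-3}$. Since $am_0\lambda=o(1)$, the
bracket is below $(n-1)/2$. So the bound persists.

For the sources put
$x'_n=\ep_t^{n-1}\sum_{j\ge1}\varrho^j\mathsf N(W_{2n+2,j})$, $n\ge0$. It
obeys the same inequality, with $(x_{n_1}+x'_{n_1})x'_{n_2}$ in the sum and
$n+1,n_i+1$ in the combinatorial factors. Here $x_0=0$. The same
comparison gives $x'_n\le\lambda'_t\lambda^n(n+1)^{-3}$ as long as
$\lambda'_t\le1/K$, where
\[
\dot\lambda'=(1+Ca\lambda+Ca\lambda')\lambda',\qquad\lambda_0'=\ell^{-C}\varrho .
\]
As $Ut_*\le C$, we may take $\varrho=\ep_t/\Xi$. Finally integrate
$\dot W_{0,j}=\Delta_{S_t}W_{2,j}$.
\end{proof}

Together with \eqref{gain} and Appendix A, this gives
\begin{equation}\label{diff}
\|W_4\|_t'\le\ell^{-C}U^2,\qquad\|W_{2,1}\|_t'\le\Xi U .
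\end{equation}

\subsection{The bubbles}

Let $g_t=\int_0^tS_s\,ds$. For given $k$, $S_s(k)$ is nonzero only while
$|A_s(k)|$ is comparable to $\ep_s$. From then on $A_s(k)$ changes by a factor
$1+o(1)$. Hence
\begin{equation}\label{g}
|g_t|\le\frac C{|A_t|+\ep_t},\qquad g_t=\frac{1+o(1)}{A_t}\ \text{ where }\vartheta_0=1,\ \vartheta_t=0 .
\end{equation}
A dyadic decomposition and \eqref{dos} give
\begin{equation}\label{g2}
\|\zeta_\alpha g_t\|_2^2\le C\ell^{d-1}/U,\qquad\|g_t\|_2^2=N_Ft\,(1+O(\eta_t)+o(1))+O(1).
\end{equation}
The two bubbles are
\[
\Pi_t(q)=(g_t*g_t)(q)=\int_pg_t(p)g_t(q-p),\qquad\Pi_t^{\rm ph}(q)=\int_pg_t(p)g_t(q+p).
\]
Let $\|F\|_\bq$ be the least $L^1$ norm of a kernel whose Fourier transform
equals $F$ at spatial momenta within $C\ell$ of $\bq$. This is a Banach
algebra norm, and $\|f*f'\|_\bq\le\|f\|_2\|f'\|_2$. Define $\|F\|_{\bq,t}$ in
the same way, requiring equality only for $|q_0|\le C\ep_t$.

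\begin{lemma}\label{bub}
If $\eta_*$ is small, there is $\kappa=o(1)$, $\kappa\ge\sqrt\ell$, such that:

(a) $\|S_r*S_s\|_\bq\le\ell^{-C}e^{r-s}$ for $r\le s$.

(b) $\|\Pi_t\|_\bq+\|\Pi_t^{\rm ph}\|_\bq=o(1/U)$ for $|\bq|\ge\kappa$.

(c) $\|\Pi^{\rm ph}_t\|_{\bq,t}\le(C\eta_t+o(1))/U$ for $|\bq|\le\kappa$.

(d) $\|(1-\hat w\Pi_t)^{-1}\|_\bq\le C$ for all $\bq$.
\end{lemma}

\begin{proof}
(a) In position space $\int|S_r||S_s|\le\wt(S_r)\|S_s\|_\cM\le\wt(S_r)\wl(S_s)$.

(b) By (F2) and Dini's theorem, the measure of
$\{\bk\in\cF:\operatorname{dist}(\bk+\bq,\cF)\le C\ell\}$ tends to zero
uniformly in $|\bq|\ge\kappa$, if $\kappa\to0$ slowly enough. So only
$o(\ell^{1-d})$ pairs of sectors contribute. Use \eqref{g2}.

(c) Consider one of the $C\ell^{1-d}$ contributing pairs $f=\zeta_\alpha g_t$,
$f'=\zeta_{\alpha'}g_t$. The two sectors are close, so we may assume
$\partial_ie\ge c$ on both. The parts of $f,f'$ with $|p_0|\le C\ep_t$ have
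squared norm $C\ell^{d-1}$ and are negligible. The remaining parts $f_\pm$,
with $\pm p_0>C\ep_t$, pair only with parts $f'_\pm$ of the same sign. In
position space we must bound $\int|f_\pm(-x)f'_\pm(x)|dx$.

Fix $p_0>0$ and $\bp_\perp$. Let $\xi$ be the coordinate $p_i$ measured from
the lattice point nearest to the zero of $\Re A_t$, and let $v$ be the value
of $\partial_ie$ at the centre of the sector. By \eqref{g}, $f_+$ differs from
\[
\frac{i\,\zeta_\alpha|_{\xi=0}}{p_0+v(1-e^{-i\xi})}\,1_{C\ep_t<p_0<\ell}
\]
by a function of norm at most $(C\eta_t+o(1))(\ell^{d-1}/U)^{1/2}$. The
displayed function is a power series in $e^{-i\xi}$. So its kernel lives on
one side of the plane $x_i=0$. The part on this plane and the part that
wraps around the torus are negligible. The kernel of $f'_+$ is concentrated
on the same side, and Cauchy--Schwarz gives the bound. Negative frequencies
follow by symmetry.

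(d) By (b) we may assume $|\bq|\le\kappa$. Let $\omega=1-\hat\varphi^2$, so
$\hat w=U'\omega$. By scaling, $\|\omega^n\|_\bq\le Cn^d$ and
$\|\omega\,q_j/|\bq|^2\|_\bq\le C/Q$. Define $t_1$ by $\ep_{t_1}=T_*^{0.95}$.
For $t\le t_1$, \eqref{g2} gives $U\|\Pi_t\|_\bq\le0.96$, and the Neumann
series converges.

For $t>t_1$ put $g'=g_t-g_{t_1}$. By (a),
\[
\hat w\Pi_t=\hat w\Pi_{t_1}+Y+o(1),\qquad Y=\hat w\,(g'*g'),\qquad\|Y\|_\bq\le C.
\]
The algebra is commutative. So it suffices to show that $\|Y^d\|_\bq$ is
smaller than any given constant when $\eta_*$ and $U$ are small.

Write $g'*g'$ as a sum of $C\ell^{1-d}$ terms $\mu=f*f'$, with
$f=\zeta_\alpha g'$ and $f'=\zeta_{\alpha'}g'$. Each has
$\|f\|_2\|f'\|_2\le a:=C\ell^{d-1}/U$. The even function
$E(\bk)=\Re A_{t_1}(\pi T,\bk)$ is $O(\ep_{t_1})$ on the support of $g'$. So
$(Ef)*f'-f*(Ef')$ has norm at most $C\ep_{t_1}a$. We claim that
\begin{equation}\label{cur}
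(Ef)*f'-f*(Ef')=\bq\cdot J,\qquad\|J-\mathbf v_\alpha\mu\|_\bq\le C(\kappa+\eta_*)a,
\end{equation}
where $\mathbf v_\alpha$ is $\nabla e$ at the centre of the sector.

For the part $e$ of $E$, use
$e(\bp)-e(\bp-\bq)=\bq\cdot\int_0^1\nabla e(\bp-s\bq)ds$ and expand the
trigonometric polynomial. For the part $\Re\Sigma$, fix the time and test
the position space function $f'\,\Re\Sigma f-f\,\Re\Sigma f'$ against a
$1$-Lipschitz function on $\Lambda$. The result is a matrix element of a
commutator, bounded by $[\Sigma]\|f\|\|f'\|$. By Hahn--Banach the function
is the lattice divergence of a vector field with $\ell^1$ norm at most
$C[\Sigma]\|f\|\|f'\|$. Integration over time proves \eqref{cur}.

Take $d$ such terms. By Cramer's rule, $\bq\det(J_1,\dots,J_d)$ has norm at
most $C\ep_{t_1}a^d$. So $\|\omega\det(J_1,\dots,J_d)\|_\bq\le C(\ep_{t_1}/Q)a^d=o(a^d)$.
By \eqref{cur},
\[
|\det(\mathbf v_{\alpha_1},\dots,\mathbf v_{\alpha_d})|\ \|\omega\mu_1\cdots\mu_d\|_\bq\le(C\eta_*+o(1))a^d .
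\]
The $d$-tuples with determinant at least $\delta$ in modulus thus contribute
at most $(C\eta_*+o(1))/\delta$ to $\|Y^d\|_\bq$. By \eqref{F3} and Fubini's
theorem, the other $d$-tuples form an arbitrarily small fraction of all if
$\delta$ is small. Choose first $\delta$ and then $\eta_*$.
\end{proof}

Let $V_t$ be the vertex $V_0$ with $\hat w$ replaced by the ladder sum
$\hat w_t=\hat w/(1-\hat w\Pi_t)$. By the lemma, $|V_t|^{\rm sec}_t\le CU$, and
$\|\hat w_t-U'\|_\bq=o(U)$ for $|\bq|\ge\kappa$. This $C$ does not depend on
$C_1$, and we take $C_1=2C$.

\subsection{The quartic vertex and the self-energy}

\begin{lemma}\label{close}
The flow exists on $[0,t_*]$ and satisfies (H). Moreover $\eta_t=o(1)$ and
$|W_4-V_t|_t^{\rm sec}=o(U)$.
\end{lemma}

\begin{proof}
For fixed $U$ the flow is an ordinary differential equation with locally
Lipschitz right side in the norm $\|\cdot\|_0$. By continuity it suffices to
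show that (H) implies strictly better bounds. Put
$y_t=U^{-1}|W_4-V_t|^{\rm sec}_t$.

\emph{The vertex.} Let $\mathcal B_{rs}(V,V')=\frac12\Delta_{S_s}\{V,V'\}_{S_r}$.
Insert the equation for $W_6$ into that for $W_4$. Lemma \ref{power} bounds
the term with $W_8$, and we get, in both norms,
\begin{equation}\label{loop}
W_4(t)=V_0+\iint_{r<s<t}\mathcal B_{rs}(W_4(r),W_4(r))\,dr\,ds+O(\ell^{-C}U^2).
\end{equation}
Fix the external sectors. There are $C\ell^{1-d}$ sectors for the loop line,
and then $C$ sectors for the tree line. By Lemma \ref{lines},
\begin{equation}\label{bil}
|\mathcal B_{rs}(V,V')|_t^{\rm sec}\le Ce^{r-s}|V|_r^{\rm sec}|V'|_r^{\rm sec},
\end{equation}
with $C$ independent of $\ell$. So replacing $W_4(r)$ by $V_r$ in \eqref{loop}
costs $CU^2\int_0^ty_r\,dr$. Three kinds of graphs remain.

In the first kind the loop line begins and ends at the same vertex. The
tree line then carries an external momentum in $\cS_t$, which forces
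$r\ge t-C$. These graphs give $O(U^2)$.

The second kind is the ladder $2\hat w_r^2\,S_r*S_s$. By Lemma \ref{bub}(a) we
can replace $\hat w_r$ by $\hat w_s$ at total cost $\ell^{-C}U^2$. The integral
is then exactly $\hat w_t-\hat w$.

The third kind are the particle-hole graphs. In them the argument of each
$\hat w_r$ is the loop momentum plus external momenta. Only a fraction
$C\kappa^{d-1}$ of the loop sectors makes its spatial part smaller than
$2\kappa$. As in \eqref{bil}, we can therefore replace $\hat w_r$ by $U'$ at
total cost $o(U)$. What is left is a bounded number of terms
$\pm U'^2\Pi_t^{\rm ph}$, evaluated at differences of external momenta. By
Lemma \ref{bub}(b),(c),
\begin{equation}\label{y}
y_t\le o(1)+C\eta_t+CU\int_0^ty_r\,dr .
\end{equation}

\emph{The self-energy.} On the shell, replace $W_4$ in $\mathcal T_t$ by $V_t$,
and then $\hat w_t$ by $U'$. This costs $(Cy_t+o(1))U\ep_t$ and leaves
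$-U'\int_pS_t$. The leading term \eqref{lead} is odd in $A_t$. So \eqref{dos}
gives
\[
\sup|\sigma_t|\le(Cy_t+C\eta_t+o(1))U\ep_t .
\]
The Lipschitz constant of $\sigma_t$ obeys the same bound without the factor
$\ep_t$. To see this, it is enough to consider spin shifts with
$|p|\le c\ep_t$. A difference of the cutoff in \eqref{sig} is covered by the
bound on $\mathcal T_t$ just obtained. A difference of $W_4$ is covered by
\eqref{diff}. For a difference of $S_t$ make the same two replacements and
use $\int\delta_pS_t=0$.

The differences of order $n\ge2$ contribute at most
$C\int_0^t(\ep_t/\ep_s)^{n-1}(U/\ell)\,ds=o(1)$ to $\eta_t$. Thus
\[
\eta_t\le o(1)+CU\int_0^t(y_s+\eta_s)\,ds .
\]
Since $Ut_*\le C$, this, \eqref{y} and Gronwall's inequality give
$y_t+\eta_t=o(1)$.

\emph{The remaining bounds.} Let $z_j(t)$ be the supremum of $|W_4(t)|$ over
momenta with at most $j$ legs outside $\cS_t$. We know $z_0\le CU$. The inner
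legs in \eqref{loop} lie in $\cS_r$. Hence
$z_j(t)\le CU+C\int_0^t\sum_{i\le j}z_iz_{j-i}$. This is linear in $z_j$ for
$j\ge1$, so $z_j\le CU$ by induction. With \eqref{diff}, $\|W_4\|_t\le CU$.

Now $|\sigma_s|=o(U\ep_s)$ and $|\delta_p^2\sigma_s|\le CU|p|^2/\ep_s$. An
operator of norm $a$ and range $R$ has commutators of norm at most $CaR$
with $1$-Lipschitz functions, as one sees by cutting $\Lambda$ into cubes of
side $R$. So \eqref{jack} gives $[\sigma_s]=o(U)$, and $[\Sigma_t]=o(1)$.
\end{proof}

\subsection{Removing the truncation}

\begin{lemma}\label{trunc}
For $\|\phi\|_\infty,\|\bar\phi\|_\infty\le TU^{0.49}$, the quantity
$\beta|\Lambda|(P(\phi)-P(0))$ equals the field-independent part of $W(t_*)$,
up to an error smaller than every power of $T_*$.
\end{lemma}

\begin{proof}
Let $R_t$ be the part of $\frac12\{W,W\}_{S_t}$ omitted in \eqref{flow}. Let
$G_0$ be the exponential of the terms of degree above $m_0$ in the initial
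action, and solve
\begin{equation}\label{G}
\dot G=\Delta_{S_t}G+\{W,G\}_{S_t}+R_tG .
\end{equation}
Integration by parts gives
$\int d\mu_D(\bar\psi,\sigma\psi)F=\int d\mu_D(\Delta_{D^2\sigma}-\tr D\sigma)F$.
With \eqref{flow}--\eqref{S} it follows that $\int d\mu_{D_t}e^{W}G$ changes only
by a $\phi$-independent factor. Since $D_{t_*}=0$, we have to show that
$G_{t_*}(0)-1$ is small.

We use the stochastic representation of \eqref{G}, as in \cite{DFG}. Only
finitely many Grassmann variables are involved, so an Euler scheme with time
step $\delta$ converges. It gives $G_{t_*}(0)$ as the limit of the Gaussian
expectation of $G_0(\Psi_0)\prod_s(1+\delta R_s(\Psi_s))$, where
\[
\Psi_s=\Psi_{s+\delta}+\xi_s+\delta\,\{W(s),\psi\}_{S_s}(\Psi_{s+\delta}),\qquad\Psi_{t_*}=0 .
\]
The $\xi_s$ are independent fields with covariance $\delta S_s$.

The field $\Psi_s$ has Fourier support in $\cS_s$. So we may replace $W(s)$ and
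$R_s$ by sums of diagrams. At each use of a diagram, represent every loop
line by a new independent Gaussian field. Iteration then writes $\Psi_s$ as a
superposition of trees as in Lemma \ref{tree}. The loop fields are private
leaves. The other leaves are $\sum_{r\ge s}\xi_r$, with $\gamma^2\le\ell^{-C}\ep_s$.
Sources and relative positions within a vertex go into the operators $K_v$.

Let $a_s$ be the sum of the bounds which Lemma \ref{tree} gives for these
trees, and let $\gamma_*=\ell^{-C}U^{-1/3}$. By Lemma \ref{power}, and with
integrals standing for Riemann sums,
\[
a_s\le\gamma_*\ep_s^{1/2}+\ell^{-C}\int_s^{t_*}a_r
\Big[U^{0.4}+\sum_{n\ge1}\big(\ell^{-C}Ua_r^2/\ep_r\big)^n\Big]dr .
\]
As $\ell^{-C}U\gamma_*^2\le U^{0.3}$, backward induction gives
$a_s\le2\gamma_*\ep_s^{1/2}$. The terms of $R_s$ and $\log G_0$ have degree above
$m_0$ and obey the same power counting. Hence the bounds for $R_s(\Psi_s)$ and
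$\log G_0(\Psi_0)$ are at most $\beta L^dU^{m_0/10}$. The Gaussian expectation
is a state, so it is bounded by the operator norm.
\end{proof}

\subsection{Proof of Theorem \ref{GL}}

By Lemma \ref{trunc} and Cauchy's estimate we may compute with $W_{0,j}(t_*)$.
Odd $j$ do not occur. Root a diagram for $W_{0,j}$ at the vertex carrying
one of the sources, and apply Lemma \ref{tree} with all leaves private. Its
value per unit volume is at most its weight, times the mean modulus of that
source, times the suprema of the others. So Lemma \ref{power} gives the
first bound on $P_4=-W_{0,4}$, and bounds the terms $j\ge6$ by $T^2U^{2.9}$.

Let $b$ be the value of the kernel of $P_4$ at zero momenta. The kernel has
$3d+1$ differences on the scale $\ep^\circ_{t_*}=T$. Subtract $b$ and multiply by
a smooth cutoff on the scale $TU^{0.2}$. The result has $L^1$ norm at most
$U^{0.2}\Xi^4\beta^2$ in position space. This is the second bound on $P_4$.

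Let $\gamma_t(k,q)$ be the kernel $W_{2,1}$, with fermion momenta $k$ and $q-k$.
Insert the equation for $W_{4,1}$ into that for $\gamma_t$, as in \eqref{loop}.
The term with $W_{6,1}$ and the graphs of the first kind are $O(\Xi U)$. For
$k,q-k\in\cS_t$, Lemma \ref{close} leaves
\[
\gamma_t=1+o(1)+\iint_{r<s<t}\int_p\gamma_r(p,q)\,\big[S_r(p)S_s(q-p)+S_s(p)S_r(q-p)\big]\,(\hat w_r(q)+o(U)).
\]
Since $\int_p|S_r||S_s|\le Ce^{r-s}$, Gronwall's inequality gives
$\gamma_t=(1-\hat w\Pi_t)^{-1}+o(1)$ on the shell. For $|\bq|\le T_*^{0.95}$ this is
$1+o(1)$.

For $j\ge2$, the term $\Delta_{S_t}W_{4,j}$ changes $W_{2,j}$ by only
$O(\Xi^jU\ep_t^{1-j})$. Without it the equations for $W_{2,j}$ and $W_{0,j}$ are
those of free fermions with source vertex $\gamma_t$. At zero momenta the
free expression is $\int_k\log(1+|\phi|^2|g|^2)$, with $g=g_{t_*}$. So
$b=\frac12\int_k|g|^4+o(\beta^2)$, which is comparable to $\beta^2$ by \eqref{g}
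and \eqref{dos}. This proves (b).

In the same way $\pi=W_{0,2}$ is the sum of its initial value and of
\begin{equation}\label{pi}
\int_0^{t_*}\!ds\,\Big(\int_0^s\!dr\int_p\gamma_r\gamma_r'\,\big[S_r(p)S_s(q-p)+S_s(p)S_r(q-p)\big]+O(\Xi U+\ell^{-C}\ep_s)\Big).
\end{equation}
Here $\gamma'$ is the vertex of $\bar\phi$, and the error is bounded in
$\|\cdot\|_s$. With $\Pi=\Pi_{t_*}$ this gives $\pi=\Pi/(1-\hat w\Pi)+o(1/U)$. The
value of $\pi(0)$ now follows from \eqref{g2}.

For $|\bq|\le T_*^{0.95}$, take the symmetric second difference of \eqref{pi} at
zero, and replace $\gamma\gamma'$ by one. By \eqref{diff} the error in the
$s$-integrand is $(o(1)+\ell^{-C}\ep_s)\min(1,|\bq|/\ep_s^\circ)^2$. The initial
value contributes $\ell^{-C}\min(1,|\bq|/\ep_0^\circ)^2$. Since $\pi$ is even,
\begin{equation}\label{pidiff}
\pi(0)-\pi(\bq)=\Pi(0)-\Pi(\bq)+o\big(\log(1+\beta^2|\bq|^2)\big).
\end{equation}
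For $|\bq|\le Q$ we have
\begin{equation}\label{Pidiff}
\Pi(0)-\Pi(\bq)=\tfrac12\|g-g(\cdot-\bq)\|_2^2\ge c\log(1+\beta^2|\bq|^2).
\end{equation}
Indeed, by \eqref{F3}, $|\bq\cdot\nabla e|\ge c|\bq|$ on a fixed fraction of $\cF$.
There $|g(p-\bq)|\le\frac12|g(p)|$ whenever $|A_{t_*}(p)|\le c|\bq|$. This proves
\eqref{Pidiff} for $|\bq|\ge CT$. For smaller $\bq$ use
$\|g-g(\cdot-n\bq)\|_2\le n\|g-g(\cdot-\bq)\|_2$.

For $|\bq|\le T_*^{0.95}$, part (a) follows from \eqref{pidiff}, \eqref{Pidiff}
and $\pi\ge0$. For $T_*^{0.95}\le|\bq|\le Q$ we get $\Pi(\bq)\le\Pi(0)-c/U$. If
$\tau\le2U$, this gives $U'\Pi(\bq)<1$. Then
$\hat\varphi^2\Pi/(1-\hat w\Pi)\le\max(\Pi,0)$, which suffices. For $|\bq|>Q$,
$\hat\varphi$ vanishes. \qed

\section{Long-range order}

\subsection{Consequences of the Lee--Yang theorem}

Write $B(a)=\sum a_xB_x$ and $B^*(a)=\sum a_xB_x^*$. Put
\[
Z=\tr\big[e^{B^*(z')+B(w')}\,e^{-\beta H+B^*(z)+B(w)}\big],
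\]
and let $Z(z,w)=Z(w,z)$ be its value at $z'=w'=0$. The Gibbs state with
$w=\bar z$ is $\omega_z$. For an operator $X$ we put
$|X|^2=(\Re X)^2+(\Im X)^2$.

\begin{lemma}\label{LY}
$Z$ is the locally uniform limit of Trotter approximations. If every site
and time step is given its own pair of variables $z,w$, each approximation is
a real multi-affine polynomial. It is invariant under
$(z,w)\mapsto(\lambda z,w/\lambda)$ and does not vanish when all variables have
positive real part.
\end{lemma}

This is the theorem of \cite{RMZT} in the variables that we need. A proof is
in Appendix B. At $z=w=r>0$ define
\[
m=\partial_z\log Z,\qquad\mathsf K=\partial_z\partial_w\log Z,\qquad\Gamma=-\partial_z\partial_z\log Z,\qquad\chi=\mathsf K+\Gamma .
\]
The matrix $\mathsf K$ is the Duhamel covariance of $B^*$ and $B$, and $\chi/2$ is
that of $\Im B$. So both are positive semidefinite.

\begin{lemma}\label{cons}
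(a) Every derivative of $Z$ of order $n$ in nonnegative directions, divided
by $Z$, is a product of $n$ functions $f(z,w)$ with the following property:
$f(r,r)\ge0$, and $|f(z,w)-f(r,r)|\le\frac{2\theta}{1-\theta}f(r,r)$ if
$|z/r-1|,|w/r-1|\le\theta<1$.

(b) At positive $z,w$, the matrices $\mathsf K$ and $\Gamma$ have nonnegative
entries. Also $\chi r=m$.

(c) Let $a\ge0$, let $X$ be $\Re B(a)$ or $\Im B(a)$, and let $|z/r-1|\le\frac12$.
Then $\omega_z(X^{2n})\le C_n\,\omega_r(|B(a)|^2)^n$.

(d) If $r$ is constant, $z,w$ are real and $|w|\le r$, then
\[
\log|Z(z,w)|\le\log Z(r,r)+\tfrac12\langle z,\chi z\rangle+\tfrac12\langle r,m\rangle .
\]

(e) If $r=r'+\rho$ with $r',\rho>0$, then
\[
|Z(r'+\rho e^{i\alpha},r'+\rho e^{-i\alpha})|\le Z(r,r)\exp\big(-2(\langle\rho,m\rangle-\langle\rho,\chi\rho\rangle)(1-\cos\alpha)\big).
\]
\end{lemma}

\begin{proof}
It suffices to argue for the polynomials.

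(a) By the Gauss--Lucas theorem, the quotient of two successive derivatives
has nonnegative real part. Apply the Schwarz lemma.

(b) By invariance, $Z\ne0$ for $\Im z>0>\Im w$. There
$\Im\partial_{z_x}\log Z\le0$. So this function decreases in the $z$'s and
increases in the $w$'s. The identity $\chi r=m$ is a derivative of the
invariance.

(c) By (a) it is enough to treat $z=r$ and $X=\Re B(a)$. The function
$\omega_r(e^{sX})$ has no zeros with $\Re s>0$, so its even part has only
imaginary zeros. The product formula for the even part gives the claim, as
in \cite{New}.

(d) This is an inequality of Sz\'asz type, cf.\ \cite{BB}. Let $n$ be the number
of $w$-variables. The polynomial
$\mathsf p(\zeta,\zeta')=Z(r\zeta,r/\zeta')\prod\zeta'$ is homogeneous of degree $n$
and has no zeros with all variables in the upper half-plane. So for real
$v=(\zeta,\zeta')$ we have $\mathsf p(t\mathbf 1+v)=\mathsf p(\mathbf 1)\prod(t+\lambda_i)$
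with real $\lambda_i$. Let $\mathsf H$ be minus the Hessian of $\log\mathsf p$ at
$\mathbf 1$. Its entries are nonnegative, as in (b). From
$\log|\lambda|\le\frac12(\lambda^2-1)$,
\[
\log|\mathsf p(v)/\mathsf p(\mathbf 1)|\le\tfrac12\big(\langle v,\mathsf Hv\rangle-\langle\mathbf 1,\mathsf H\mathbf 1\rangle\big).
\]
By multi-affinity we may assume $\zeta'=\pm1$. The right side is then at most
$\frac12\langle z,\Gamma z\rangle+r\|\mathsf Kz\|_1$, by time translation invariance.
In the Trotter limit $0\le\mathsf K\le m/r$, so
$r\|\mathsf Kz\|_1\le\langle r,m\rangle^{1/2}\langle z,\mathsf Kz\rangle^{1/2}$.

(e) By invariance, the Laurent polynomial $Z(r'+\rho\zeta,r'+\rho/\zeta)$ has only
negative zeros. So it is $Z(r,r)$ times a power of $\zeta$ times factors
$1-p+p\zeta$, $0\le p\le1$. At $\zeta=e^{i\alpha}$ such a factor has modulus at
most $e^{-p(1-p)(1-\cos\alpha)}$. The second derivative at $\alpha=0$ identifies
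$\sum p(1-p)$.
\end{proof}

We compare equal-time and Duhamel products by the inequality
$0\le\omega(X^2)-(X,X)\le\frac12\big(\beta(X,X)\,\omega([X,[H,X]])\big)^{1/2}$, valid
for self-adjoint $X$ in the Gibbs state of $H$ \cite{DLS}. Let $X$ be $\Re B(a)$
or $\Im B(a)$, minus any constant, and let the pairing field be bounded. Then
\begin{equation}\label{FB}
0\le\omega(X^2)-(X,X)\le C\big(\beta(X,X)\big)^{1/2}\|a\|_2 .
\end{equation}

\subsection{Measuring the pair field}

The next lemma lets us treat slow modes of $B$ as random variables. The
relative entropy is denoted by $D$. All states are even.

\begin{lemma}\label{meas}
Let $\mathcal V$ be an $n$-dimensional space of real functions on $\Lambda$ with
Fourier support in $|\bq|\le Q$, and let $s\ge1$. Let $\omega$ be a state, and let
$v$ be the mean of $\omega(|B(a)|^2)$ over an orthonormal basis of $\mathcal V$.
There is a random state $\hat\omega$ with the following properties.

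(a) For the Gibbs state $\omega'$ in any bounded pairing field,
\[
\EE D(\hat\omega\|\omega')\le D(\omega\|\omega')+C\beta n/s^2+n\log(C+Cv/s^2).
\]

(b) Let $a\in\mathcal V$, let $X$ be $\Re B(a)$ or $\Im B(a)$, and put
$\varepsilon=s\|a\|_2+Q^{d/2}\|a\|_1$. Then
$\EE\operatorname{Var}_{\hat\omega}X\le C\varepsilon^2$. If $f$ has operator
Lipschitz constant at most $C$, then
\[
\big|(\EE f(\hat\omega(X))^2)^{1/2}-\omega(f(X)^2)^{1/2}\big|\le C\varepsilon .
\]
\end{lemma}

\begin{proof}
The operators $\Re B_x$ commute. Let $Y$ be the projection of the vector
$(\Re B_x)$ on $\mathcal V$. Measure it with the Kraus operators
$K_y=(2\pi s^2)^{-n/4}e^{-|Y-y|^2/4s^2}$. The conditional states $\omega_y$ have mean
variance at most $s^2\|a\|_2^2$ for $\Re B(a)$.

Their average is $\omega$ conjugated by $\exp(i\sum\xi_x\Re B_x)$ and averaged over a
Gaussian $\xi\in\mathcal V$ with covariance $1/4s^2$. Here $\EE\xi_x^2\le CQ^d$ and
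$\sum\EE\xi_x^2=n/4s^2$. Terms linear in $\xi$ average to zero, so the energy changes
by at most $Cn/s^2$. The conjugation changes $B(a)$ by at most $C\sum|a_x\xi_x|$ in
norm.

The density matrix $\omega_y$ has the same spectrum as
$\sigma_y\propto\omega^{1/2}K_y^2\omega^{1/2}$, and $\EE\sigma_y=\omega$. So the mean loss
of entropy is $\EE D(\sigma_y\|\omega)$. The state $\sigma_y$ is the image, under a fixed
channel, of the conditional law of $Y$ given $y$. By monotonicity of $D$, the loss
is at most the mutual information of $y$ and $Y$. This is at most
$\frac n2\log(1+v/s^2)$.

Now measure $\Im B$ in the same way. The claims follow from the triangle
inequality.
\end{proof}

We always have $v\le C|\Lambda|/n$. Besides affine $f$, we use
$f_\lambda(x)=x-x\vartheta(x^2/\lambda^2)$. It vanishes for $|x|\le\lambda$, equals $x$ for
$|x|\ge2\lambda$, and is operator Lipschitz uniformly in $\lambda$.

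\subsection{The modulus of the pair field}

We now choose the temperature. Raise $U'$ from $0$ to $U$ at $T=T_*^{0.99}$, and
then lower $T$ with $U'=U$. By Theorem \ref{GL}(a), $\tau<0$ on the first part of
this path, and $\tau>2U$ at $T=T_*^{1.01}$. Also $\tau$ is continuous. Stop when it
first equals $2U$. Let $I_U$ be an open interval just before this point on which
$\tau>U$. From now on $T\in I_U$, $L\ge L_0$ is a power of two, and
\[
M=U^{-1}\sqrt{\tau/2b},\qquad cTU^{-1/2}\le M\le CTU^{-1/2}.
\]
For every function $\psi$ on $\Lambda$,
\begin{equation}\label{square}
H=H^{\rm reg}-\sum_x\Big(\psi_x\tB_x^*+\bar\psi_x\tB_x-\frac{|\psi_x|^2}U\Big)
-U\sum_x\Big(\tB_x-\frac{\psi_x}U\Big)^*\Big(\tB_x-\frac{\psi_x}U\Big).
\end{equation}
The order of the last two factors matters only to $O(Q^d)$ per site.

\begin{lemma}\label{start}
In the uniform field $h_*=T_*^{1.2}$, that is for $z=\beta h_*$, we have
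$\omega_z(|\tB_x|^2)\le C_0M^2$.
\end{lemma}

\begin{proof}
For $h$ comparable to $h_*$, Lemma \ref{cons}(b) and \eqref{FB} bound the variance
of $\tB_x$ by $CQ^d(T/h+h^{-1/2})\le CT_*^{2.1}$. Here we use $d\ge3$.

To bound the mean $m$, first take $L=L_0$ and $h=2h_*$, and follow the path above,
with coupling $U'$ in $H$. By \eqref{square} with $\psi=0$, the pressure is at least
$P(h)\ge P(0)$. By \eqref{square} with $\psi=U'm$ and the variational principle, it
is at most $P(\phi)-(\phi-h)^2/U'+CT_*^{2.1}$, where $\phi=h+U'm$. As long as
$\phi\le TU^{0.49}$, Theorem \ref{GL} therefore gives
$b\phi^4\le2U\phi^2+CT^2U^{2.9}$. So $\phi\le CTU^{1/2}$. By continuity this holds on
the whole path, and $m\le CM$.

The pressures for $L$ and $L_0$ differ by $C/L_0$. By convexity in $h$, the bound
carries over to all $L$ at $h=h_*$.
\end{proof}

Divide $\Lambda$ into \emph{boxes} of side $L_0$. Divide these into \emph{cells} $i$,
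whose side is the power of two in $[\beta,2\beta)$. Put
\[
\sB_i=\frac1{M|i|}\sum_{x\in i}\tB_x=B(a_i),\qquad a_i\ge0 .
\]
From now on the fields have the form $\sum_iz_ia_i$, and $m$, $\chi$ refer to the
variables $z_i$. Lemma \ref{cons} holds for these variables too. Distances are
measured in cells, and $N_0$ is the side of a box. The uniform field $h_*$ becomes
$z_i=h_1:=\beta h_*M|i|\ge\beta T_*^{-0.7}$.

Call $r$ \emph{admissible} if $0<r\le h_1$ and
$r_i\le(1+|i-j|/N_0^2)^{2d}r_j$ for all $i,j$. The admissible fields form a convex
set. A lattice translation by $O(L_0)$ sites changes such a field by a factor
$1+o(1)$. By Lemma \ref{cons}(a), moments of the pair field in nonnegative
directions therefore vary only by a factor $1+o(1)$ within a box.

\begin{lemma}\label{rigid}
Let $r$ be admissible and $|z/r-1|\le\frac12$. On average over every box,
\[
\omega_z(|\sB_i|^2)=1+o(1),\qquad\omega_z(|\sB_i-\sB_j|^2)=o(1)\quad\text{for neighbours }i,j.
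\]
The fourth moments of $\Re\sB_i$ and $\Im\sB_i$ are bounded by $C$.
\end{lemma}

\begin{proof}
Assume first that all box averages of $\omega_r(|\tB_x|^2)$ are at most $2C_0M^2$; we
may take $C_0\ge1$. Then $\omega_r(|\tB_x|^2)\le CM^2$ and $|\omega_z(B_x)|\le CM$ for all
$x$. By Lemma \ref{cons}(c), the moments of order $2n$ of $\Re\tB_x$ and $\Im\tB_x$ in
$\omega_z$ are at most $C_nM^{2n}$. This gives the last claim.

Regard a box as a torus, and let $\omega'$ be its Gibbs state in zero field. Let
$\omega$ be the restriction of $\omega_z$ to the box. Compare $\omega_z$ with the product of
$\omega'$ and the restriction of $\omega_z$ to the complement. The variational principle
and subadditivity of entropy give
\[
TL_0^{-d}D(\omega\|\omega')\le C/L_0+Ch_*M\le T^2U^3 .
\]
Defining $\tB$ on the small torus changes it only by $C/(QL_0)$ in mean square norm.

Apply Lemma \ref{meas} on the small torus, with all modes $|\bq|\le Q$ and $s=1$. Let
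$\lambda=cMU^{-0.01}$. Define $\psi_x/U$ by applying $x\mapsto x-f_\lambda(x)$ to the real
and imaginary parts of $\hat\omega(\tB_x)$. Then $\|\psi\|_\infty\le TU^{0.49}$. The moment
bounds, with $n$ large, and Lemma \ref{meas}(b) give
\begin{equation}\label{near}
\EE\,\overline{\hat\omega(|\tB-\psi/U|^2)}\le T^2U^3 .
\end{equation}
Put $\Phi(\psi)=P(\varphi*\psi)-P(0)-\overline{|\psi|^2}/U$. By \eqref{square}, the
pressure is at least $P(0)+\Phi(UM)$. Now evaluate \eqref{square} in $\hat\omega$, and use
the variational principle for $P$, Lemma \ref{meas}(a) and \eqref{near}. This gives
\[
\EE\,\Phi(\psi)\ge\Phi(UM)-CT^2U^3\ge\tau^2/4b-CT^2U^{2.9}.
\]

For an upper bound let $\mathcal K$ be the quadratic form of $\psi$ with multiplier
$\min(1,\beta^2|\bq|^2)$, per site. Let $\psi'$ be $\psi$ with a smooth cutoff to
$|\bq|\le TU^{0.2}$. Both $\psi$ and $\varphi*\psi$ are within $CU^{-0.2}\mathcal K^{1/2}$ of
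$\psi'$ in mean. By Theorem \ref{GL}(b), the quartic term of $P(\varphi*\psi)$ differs
from $-b\overline{|\psi|^4}$ by at most $TU^{1.26}\mathcal K^{1/2}+T^2U^{2.15}$. With
Theorem \ref{GL}(a),
\[
\Phi(\psi)\le\frac{\tau^2}{4b}-b\,\overline{(|\psi|^2-U^2M^2)^2}-c\,\mathcal K+CT^2U^{2.15}.
\]
Hence $\EE\overline{|\psi|^2}=U^2M^2(1+o(1))$ and $\EE\mathcal K=o(U^2M^2)$. By \eqref{near} and
Lemma \ref{meas}(b), the two claims follow. So does
$\overline{\omega(|\tB|^2)}=M^2(1+o(1))$.

The last relation improves our assumption. The assumption holds at $r=h_1$ by
Lemma \ref{start}. By continuity it holds for all admissible $r$.
\end{proof}

Since $\beta\|a_i\|_2^2\le C\beta^{1-d}/M^2=o(1)$, \eqref{FB} shows that the Duhamel product
$(\sB_i^*,\sB_i)$ also has box averages $1+o(1)$. In particular $m_i\le1+o(1)$.

\subsection{The spin-wave relation}

\begin{lemma}\label{ricc}
Let $r$ be admissible and $|v|,|v'|\le r$. Let $\dot r$ be a real function with
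$|\dot r|\le\rho$, where $\dot r$ and $\rho$ vary by $o(\rho)$ in each box. Then
\[
\Big|\partial_{\dot r}\langle v,\chi v'\rangle+\sum_i\dot r_i(\chi v)_i(\chi v')_i\Big|
\le C\sum_i\rho_i\big(|1-m_i|^{1/2}+o(1)\big).
\]
\end{lemma}

\begin{proof}
By polarization let $v=v'$. Evaluate at $z=r+sv$, $w=r-sv$ the functions
\[
m_i(s)=\partial_{z_i}\log Z,\qquad d_i(s)=\partial_{z_i}\partial_{w_i}Z/Z,\qquad n_i(s)=m_i(s)m_i(-s).
\]
They are analytic and bounded by $C$ for $|s|\le\frac34$. We have
$m_i'(0)=-(\chi v)_i$. Also $\partial_s^2\log Z=-2\langle v,\chi v\rangle$ at $s=0$, so
$\partial_{r_i}\langle v,\chi v\rangle=-m_i''(0)$. Finally
\begin{equation}\label{mm}
m_i\,m_i''(0)=(\chi v)_i^2+\tfrac12n_i''(0).
\end{equation}
Let $\bar d,\bar n$ be the averages over a box. For imaginary $s$ with $|s|\le\frac12$ we
have $w=\bar z$, so $\bar d(s)=1+o(1)$ by Lemma \ref{rigid}. By Vitali's theorem the same
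holds on the disc $|s|\le\frac12$.

The difference $d_i-n_i=\mathsf K_{ii}$ is nonnegative on both axes. For imaginary $s$ it
is a variance, and for real $s$ we use Lemma \ref{cons}(b). So the even function
$\bar n$ is at most $1+o(1)$ on both axes. Taylor's formula gives, for
$0<s\le\frac12$,
\[
\tfrac12s^2|\bar n''(0)|\le1-\bar n(0)+o(1)+Cs^4 .
\]
Hence $|\bar n''(0)|\le C|1-m_i|^{1/2}+o(1)$ for $i$ in the box. Multiply \eqref{mm} by
$\dot r_i$ and sum.
\end{proof}

Without the error term, the lemma says that $\chi^{-1}-r$ does not depend on $r$.

\subsection{Order on intermediate scales}

In a uniform field $r=h$ we write $m(h)$ for $m_i$.

\begin{lemma}\label{meso}
There is $h_2\le h_1/2$ such that, for all large $L$, $m(h_2)=1-o(1)$ and
\[
\omega_h(|\sB_i-\sB_j|^2)=o(1)\qquad\text{for }0<h\le h_2,\quad|i-j|\le T_*^{-40}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $p_h(\bq)=h\hat\chi(\bq)$ for $\bq\in[-\pi,\pi]^d$, with $|\bq|$ the maximum
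norm. Suppose that $m=1-o(1)$ on $[h,h_1]$. We claim that
\begin{equation}\label{spread}
p_h(\bq)=o(1)\qquad\text{if }(h/h_1)^{2/5}=o(|\bq|).
\end{equation}
Lemma \ref{ricc}, applied to plane waves, gives $h\partial_hp=p-p^2+o(1)$. By Lemma
\ref{cons}(b), $m-p_h(\bq)$ is a positive combination of functions $1-\cos\bq\cdot j$. So
\[
m-p_h(n\bq)\le n^2(m-p_h(\bq)).
\]
By Lemma \ref{rigid}, $m_i(s)-m_j(s)$ is $o(1)$ in mean square for neighbours and
imaginary $s$. So is its derivative at $s=0$. Therefore $p_{h_1}(\bq)=o(1)$ for $|\bq|\ge1$.

Suppose $p_h\le\frac12$ for $|\bq|\ge\sigma$, where $\sigma\le1$. Then
$1-p_h\ge\frac13\cdot10^{-4}$ for $|\bq|\ge\sigma/100$. By the differential equation,
$p\le\frac12$ for these $\bq$ at the field $10^{-5}h$. Iteration gives $p_h\le\frac12$ for
$|\bq|\ge C(h/h_1)^{2/5}$. Lowering $h$ further gives \eqref{spread}.

\emph{Step 2.} Put $\kappa_1=T_*^{1/2}$, $\sigma_k=\kappa_k^{0.39}$ and
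$\kappa_{k+1}=\sigma_k^{2.9}\le\kappa_k^{1.1}$. Let $E_k$ be a smooth Fourier cutoff, equal to one
for $|\bq|\le\sigma_k$ and to zero for $|\bq|\ge2\sigma_k$. Let $E_0=1$ and $\sigma_0=\kappa_0=1$.
Since $d\ge3$,
\begin{equation}\label{count}
\beta\sigma_{k-1}^d=o(\kappa_kh_1).
\end{equation}
We prove by induction, for each fixed $k\ge1$:
\begin{itemize}
\item[(i)] $m(h)=1-o(1)$ for $\kappa_kh_1\le h\le h_1$;
\item[(ii)] $\omega_h(|\sB_i-(E_k\sB)_i|^2)=o(1)$ for $h\le\kappa_kh_1$.
\end{itemize}
For $h\le\kappa_{k-1}h_1$, statement (ii) for $k-1$, Lemma \ref{cons}(b) and \eqref{FB} give
\[
1+o(1)=\omega_h(|E_{k-1}\sB|^2)=m^2+O(\sigma_{k-1}^d/h)+o(1).
\]
This proves (i).

For (ii) put $h'=\kappa_kh_1$ and $E=E_{k-1}-E_k$, and let $N$ be the number of cells. Fix a
large number $a$. Let $\phi=ah'E\varsigma$, with $\varsigma_i=\pm1$. Then $|\phi|\le Cah'$. By
invariance $Z(\phi,\phi)=Z(Ca\phi,\phi/Ca)$. So Lemma \ref{cons}(d) at $r=h'$ and
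\eqref{spread} give
\[
\log Z(\phi,\phi)-\log Z(0,0)\le(3+a^4o(1))h'N .
\]
Apply Lemma \ref{meas} to $\omega_h$, $h\le h'$, with $s=1$ and the $C\sigma_{k-1}^dN$ modes that
occur in $E\sB$. We have $D(\omega_h\|\omega_0)\le3hN$. With \eqref{count} this gives
$\EE D(\hat\omega\|\omega_0)\le Ch'N$. Choose $\varsigma_i$ to be the sign of
$\hat\omega(\Re(E\sB)_i)$. The variational principle gives
\[
2ah'\,\EE\sum_i|\hat\omega(\Re(E\sB)_i)|\le(C+a^4o(1))h'N .
\]
As $a$ is arbitrary, these random variables are $o(1)$ in mean. Their squares are
uniformly integrable, by the fourth moment bound and Lemma \ref{meas}(b) for
$f_\lambda$. Lemma \ref{meas}(b) now gives $\omega_h((\Re E\sB)^2)=o(1)$. For the imaginary part
use $Z(i\phi,-i\phi)=Z(\phi,\phi)$. This proves (ii).

Finally take $k$ with $\sigma_k\le T_*^{41}$, and $h_2=\kappa_kh_1$.
\end{proof}

\subsection{Transience}

The errors in Lemma \ref{meso} add up, so its proof cannot be continued to all
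scales. We now use local fields, for which only fixed thresholds matter.

Let $\nu$ be a radial probability density on $\mathbb R^d$, comparable to
$(1+|x|)^{-2d}$, with $|\nabla\nu|\le C\nu$ and Fourier support in the unit ball. It is
obtained by convolution with $\varphi_0$. Let $\nu'=\partial_1\nu$. For a function $v$ put
$v_R=R^{-d}v(\cdot/R)$, periodized when it is used on the torus of cells. Let $\chi$ be
taken at the field $h+K\nu_R$, and define
\[
\alpha(R,K)=K\langle\nu_R,\chi\nu_R\rangle,\qquad\alpha'(R,K)=K\langle\nu'_R,\chi\nu'_R\rangle .
\]
Small $\alpha$ means that a source of strength $K$ cannot turn the phase in a region of
size $R$. Small $\alpha'$ means that it cannot twist it. Fix a Lipschitz function
$\theta$ of compact support with
$3c_0:=2\int\nu'\theta-\int\nu\theta^2>0$.

\begin{lemma}\label{step}
There are constants $\lambda\ge100$, $C_2$ and $\delta_0>0$ such that the following holds for
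small $U$. Let $h\le h_1/2$ and $m(h)\ge1-\delta_0$. Let $R\ge N_0^3$ and $K\le R$, and let
the torus have at least $R/\delta_0$ cells per side.

(a) If $\alpha'(R,K)\le c_0$, then $\alpha'(\lambda R,100K)\le c_0$.

(b) If $\alpha'(R,C_2K)\le c_0$ and $\alpha(\lambda^2R,100K)\le\frac12$, then $\alpha(\lambda R,K)\le\frac12$.
\end{lemma}

\begin{proof}
The constants $\lambda$ and $C_2$ will depend only on $d$. If the lemma is false for
them, there is a sequence of counterexamples with $U\to0$ and $\delta_0\to0$. We take all
limits along a free ultrafilter.

\emph{Step 1: a Dirichlet form.} Let $\mathcal U$ be the space of uniformly bounded
sequences of real functions on the cells. Let $\mathcal H$ be its completion, modulo null
vectors, for $(u,u')=\lim\sum\nu_Ruu'$. A \emph{profile} $\rho$ is $K$ times a fixed finite
positive combination of functions $\nu_{aR}$, with fixed $a$, translated by $O(R)$. Then
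$\rho=fK\nu_R$, where $f$ and $1/f$ are bounded, and $h+\rho$ is admissible.

By convexity of $\log Z$ we have $\langle\rho,m\rangle\ge m(h)\sum\rho_i$ at the field $h+\rho$. Also
$m_i\le1+o(1)$. So $m=1$ as an element of $\mathcal H$, and the error in Lemma \ref{ricc}
vanishes in the limit.

Put $G_fu=\chi(K\nu_Ru)$, with $\chi$ taken at $h+\rho$. By Lemma \ref{cons}(b), $G_f$ preserves
$\mathcal U$, and $0\le G_f\le1/f$ on $\mathcal H$. Along a segment of profiles, Lemma
\ref{ricc} gives $\dot G_f=-G_f\dot fG_f$. The limit commutes with integration along the
segment, since the integrands are equicontinuous by Lemma \ref{cons}(a). Solving this
equation gives the resolvent identity $G_f-G_{f'}=G_f(f'-f)G_{f'}$. Hence there is one
lower semicontinuous quadratic form $\cE:\mathcal H\to[0,\infty]$ such that for all profiles
\begin{equation}\label{dual}
(v,G_fv)=\sup_u\big[2(u,v)-(u,fu)-\cE(u)\big].
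\end{equation}
For $v\in\mathcal U$ the supremum is attained at $G_fv\in\mathcal U$.

By the spectral theorem, for $u\in\mathcal U$ and any profile, $\cE(u)$ is the limit as
$t\to\infty$ of $t(u,fu)-t^2(fu,G_{tf}fu)$. By $\chi r=m$, this expression is the limit of
\[
\frac1K\Big[\frac{t^2}2\sum_{i,j}\rho_i\chi_{ij}\rho_j(u_i-u_j)^2+t\sum_i\rho_i(\chi h)_iu_i^2\Big].
\]
The coefficients are nonnegative. So for Lipschitz $\Theta$ with $\Theta(0)=0$,
\begin{equation}\label{markov}
\cE(\Theta(u^1,\dots,u^d))\le(\operatorname{Lip}\Theta)^2\sum_k\cE(u^k).
\end{equation}
The profile is arbitrary. So $\cE$ is invariant under translations by $O(R)$ and under the
cubic group.

It follows that $\cE(u*v_R)\le\|v\|_1^2\cE(u)$ for smooth integrable kernels $v$ of the kind
used here. Indeed, by random sampling, $u*v_R$ is approximated in $\mathcal H$ by finite
combinations of translates of $u$. Such a convolution is equal in $\mathcal H$ to
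$F(\cdot/R)$ for a bounded smooth function $F$ on $\mathbb R^d$, and we write $\cE(F)$ for its
energy.

From now on lengths are in units of $R$. Put $\langle v,u\rangle=\lim\sum v_Ru$ and
$\cG(v)=\sup_{u\in\mathcal U}\langle v,u\rangle^2/\cE(u)$. Then $\cG^{1/2}$ is subadditive. By
\eqref{dual},
\begin{equation}\label{al}
\lim\alpha(aR,tK)=\sup_u\big[2\langle\nu_a,u\rangle-\langle\nu_a,u^2\rangle-\cE(u)/t\big]\le t\,\cG(\nu_a).
\end{equation}
The same holds for $\alpha'$, with $\nu_a'$ in the linear term and in $\cG$.

\emph{Step 2: stiffness grows with the scale.} Suppose $\alpha'(R,tK)\le c_0$. Let $v$ have
integral zero, finite first moment and Fourier support in the unit ball. We claim that
for large $a$
\begin{equation}\label{stiff}
\cG(v_a)\le C_v\,a^{2-d}/t .
\end{equation}
After a convolution it suffices to test with bounded $F$ that have Fourier support in
$|\bq|\le2/a$. Normalize $\sup|\nabla F|=1$. Then $|\langle v_a,F\rangle|\le C_va$, and we must show
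$\cE(F)\ge c\,ta^d$.

After a translation $|\nabla F(0)|\ge\frac12$. The cubic group acts irreducibly on
$\mathbb R^d$. So bounded linear combinations of the images of $F$ form a map
$\mathbf F:\mathbb R^d\to\mathbb R^d$ whose derivative at $0$ is the identity. Its components have
energy at most $C\cE(F)$. By Bernstein's inequality its second derivatives are at most
$C/a$. So its derivative is close to the identity on a ball of radius $ca$.

Choose $ca^d$ points $x_j$ in the ball of half this radius, such that the functions
$\theta(\cdot-\mathbf F(x_j))$ have disjoint supports and vanish at $0$. Put
$u_j=\theta(\mathbf F-\mathbf F(x_j))$. By \eqref{markov}, $\cE(\sum\pm u_j)\le C\cE(F)$ for all signs.
Averaging over the signs gives $\sum_j\cE(u_j)\le C\cE(F)$. So $\cE(u_j)\le Ca^{-d}\cE(F)$ for
some $j$.

The translate $u=u_j(\cdot+x_j)$ is bounded, and uniformly close to $\theta$ on a ball of
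radius $ca/2$. Hence $2\langle\nu',u\rangle-\langle\nu,u^2\rangle\ge2c_0$. By \eqref{al}, $\cE(u)\ge c_0t$.
This proves \eqref{stiff}.

Take $t=1$ and $v=\nu'$. Then $\lim\alpha'(\lambda R,100K)\le C\lambda^{2-d}$. Since $d\ge3$, this is
less than $c_0$ for large $\lambda$. We fix such a $\lambda$, and (a) cannot fail.

\emph{Step 3: pinning descends.} Suppose $\alpha(aR,tK)\le\frac12$. We claim that
$\cG(\nu_{C_3a})\le4/t$ for a large constant $C_3$. Given $u$, let $F=u*\nu_{C_3a}$. Then
$\cE(F)\le\cE(u)$ and $\sup|F|\ge|\langle\nu_{C_3a},u\rangle|$. Normalize $\sup|F|=1$. After a
translation and a change of sign, Bernstein's inequality gives $\langle\nu_a,F\rangle\ge0.9$. By
\eqref{al}, $\cE(F)/t\ge1.8-1-0.5$. This proves the claim.

Under the hypotheses of (b) we thus have $\cG(\nu_{C_3\lambda^2})\le0.04$. By \eqref{stiff}, also
$\cG(\nu_\lambda-\nu_{C_3\lambda^2})\le0.04$ if $C_2$ is large. So
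$\lim\alpha(\lambda R,K)\le\cG(\nu_\lambda)\le0.16$, and (b) cannot fail either.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We may assume $\delta_0\le\frac14$. Fix $h_3\in(0,h_2)$ and take $L$ large, depending on $U$ and
$h_3$. We show that for $h\in[h_3,h_2]$
\begin{equation}\label{boot}
m(h)\ge1-\delta_0\quad\Longrightarrow\quad m(h)\ge1-\delta_0/2 .
\end{equation}
Let $\eta>0$ be a small fixed number. Put $K_j=100^j\eta^{-2}$ and $R_j=\lambda^jN_0^3$. Note that
$N_0^3\le T_*^{-30}$.

Let $X=\Im\sum_i\nu'_{R_0}(i)\sB_i$. By Lemma \ref{meso}, $\omega_h(X^2)=o(1)$. The state in the field
$h+C_2K_0\nu_{R_0}$ has bounded entropy relative to $\omega_h$. So $X$ is $o(1)$ in probability in
that state too. Its fourth moment is bounded, and hence $\alpha'(R_0,C_2K_0)=o(1)$. Lemma
\ref{step}(a) gives $\alpha'(R_j,C_2K_j)\le c_0$ for all $j$ allowed by the size of the torus.

By Lemma \ref{cons}(b) and Schur's test, $\langle v,\chi v\rangle\le\sum v_i^2m_i/r_i$. So
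\[
\alpha(R_{j+1},K_j)\le CK_jR_{j+1}^{-d}/h_3\le\tfrac12
\]
for some $j$ that does not depend on $L$. Lemma \ref{step}(b) carries this bound down to
$\alpha(R_1,K_0)\le\frac12$.

Put $\rho=K_0\nu_{R_1}$ and $\sB=\sum_i\nu_{R_1}(i)\sB_i=B(a)$. By Lemma \ref{cons}(e) and
$m_i\le1+o(1)$,
\begin{equation}\label{last}
\log\frac{Z(h+\rho e^{i\alpha},h+\rho e^{-i\alpha})}{Z(h,h)}\le2K_0(1+o(1))-\tfrac12K_0(1-\cos\alpha).
\end{equation}
Apply Lemma \ref{meas} to $\omega_h$, with $\mathcal V=\mathbb Ra$ and $s=\eta/\|a\|_2$. Then
$\EE D(\hat\omega\|\omega_h)\le C\log(1/\eta)$. Let $\zeta=\hat\omega(\sB)$. The variational principle and
\eqref{last} give
\[
|\zeta|-1+\tfrac14(1-\cos\arg\zeta)\le\frac{D(\hat\omega\|\omega_h)}{2K_0}+o(1).
\]
The right side is nonnegative, and its mean tends to zero as first $U\to0$ and then
$\eta\to0$. In the same limit $\EE|\zeta|^2\to1$, by Lemmas \ref{rigid}, \ref{meso} and
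\ref{meas}(b). Also $|\zeta|^2$ is uniformly integrable, by the fourth moment bound. So
$|\zeta|\to1$ and then $\zeta\to1$ in $L^2$. Lemma \ref{meas}(b) for $f(x)=x-1$ gives
$m(h)=\omega_h(\Re\sB)\to1$. This proves \eqref{boot} for small $\eta$ and $U<U_0$, with $U_0$
independent of $h_3$.

Since $m$ is continuous and $m(h_2)=1-o(1)$, we get $m(h_3)\ge1-\delta_0$ for all large $L$. In
the original units, the expectation of $B_x$ is at least $\frac34M$ in every small positive
field, once $L$ is large. Hence $m_*\ge\frac34M\ge cTU^{-1/2}$.

On $I_U$ we have $\pi(0)=1/U+O(U)$. So Theorem \ref{GL}(a) gives $N_FU\log\beta\to1$. \qed

\section{Discussion}

Theorem \ref{main} shows that a superconducting phase exists, and that the critical
temperature is at least $\exp(-(1+o(1))/(N_FU))$. It does not describe the whole phase. The
interval $I_U$ lies just below the point where the Ginzburg--Landau coefficient $\tau$
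changes sign. We have not proved order at all lower temperatures, nor its absence above
that point, and we have not computed the prefactor of the critical temperature.

The restriction on the temperature has a single source. Theorem \ref{GL} expands in the
pair field, which must be small compared to $T$. After Lemma \ref{rigid} this expansion is
not used again. So the missing ingredient at lower temperatures is a local statement about
the modulus of the pair field.

Positivity enters twice. In \cite{SW}, positivity of an interpolation matrix keeps the Gram
constant uniform, while the tree lines are estimated in $L^1$. In Lemma \ref{tree},
positivity of $FF^*$ allows the tree lines to stay inside the operator norm, where their
oscillation can be used. Our sectors serve only to exploit (F2) at one loop. They do not
shrink with the scale, and no convexity of the Fermi surface is needed.

The second positivity is that of $\mathsf K_{ii}$ on two axes in Lemma \ref{ricc}. Unlike the
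infrared bound of \cite{DLS}, it gives no estimate of the stiffness. It only shows that the
stiffness is approximately a Dirichlet form, and this is enough for transience. The
condition $d\ge3$ is essential in \eqref{stiff}, as it must be at positive temperature.

\appendix

\section{The ultraviolet step}

Let $C^{\rm uv}=(1-\vartheta(|A|^2/\ell^2))/A$. For each fixed $n$, the function
$(1+|x|)^nC^{\rm uv}(x)$ is bounded by $\ell^{-C}$ in $L^1$ and in $L^\infty$.

A covariance $C$ has \emph{determinant bound} $\delta$ if
$|\det(\langle v_i,v_j'\rangle C(x_i,y_j))_{i,j\le n}|\le\delta^{2n}$ for all points and all unit
vectors $v_i,v_j'$. By \cite{PS}, $(-ik_0+1)^{-1}$ has a determinant bound independent of $\beta$
and $L$, and determinant bounds add when covariances are added. The difference
$C^{\rm uv}-(-ik_0+1)^{-1}$ is integrable in $k$ and so has a Gram representation. Thus
$C^{\rm uv}$ has determinant bound $\ell^{-C}$.

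Let $\mathcal W$ be the effective action for $C^{\rm uv}$, with $V_0$ and the source term as
interaction. Theorem 3 of \cite{SW} writes its term of order $n$ as $1/n!$ times a sum over
trees on $n$ vertices. The lines are covariances, and the remaining contractions form a
probability average of determinants of the above kind. The tree counting in the proof of
Theorem 1 of \cite{SW} then bounds the term with $n$ vertices $V_0$ and $j$ sources by
$(\ell^{-C}U)^n\ell^{-Cj}$ in $L^1$.

The same bound holds in $\|\cdot\|_0$. A general shift costs a spatial moment along the tree.
This is harmless because $\ep_0^\circ\le T_*^{0.98}\ll Q$. A spin shift leaves the vertices
unchanged and multiplies the covariance by $e^{\pm ipx}$, which preserves its determinant
bound. To estimate a difference, interpolate linearly between the shifted covariances. Each
derivative hits a tree line or an entry of the determinant. It costs $\ell^{-C}|p|$ times a
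power of $n+j$.

A kernel with $2n+2$ fermion legs needs at least $n$ vertices $V_0$. So in both norms
\[
\mathsf N(\mathcal W_{2n+2,j})\le(\ell^{-C}U)^n\ell^{-Cj},\qquad
\mathcal W_4=V_0+O(\ell^{-C}U^2),\qquad\mathcal W_{2,1}=1+O(\ell^{-C}U).
\]
Also $\mathcal W_2=-(\bar\psi,\sigma\psi)$ with $\sigma=O(\ell^{-C}U)$, and $\|V_0\|_0'\le U^2$.

The Dyson series shows that the partition function is a constant times the integral of
$e^{\mathcal W}$ with covariance $\vartheta(|A|^2/\ell^2)/A$. Both sides are analytic in a parameter
multiplying the interaction, so it is enough to compare power series. Absorbing $\mathcal W_2$
into the measure gives $D_0$, with $\Sigma_0=\vartheta(|A|^2/\ell^2)\sigma$. The remaining kernels form
$W(0)$, and those of degree at most $m_0$ start the flow.

\section{Proof of Lemma \ref{LY}}

First let $U=0$. A Trotter approximation is the trace of a product of free propagators and
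factors $(1+zB_x^*)(1+wB_x)$. Its invariance is conservation of particle number. In the
variables $(c_\uparrow,c_\downarrow^*)$, each factor is, up to a positive constant, the second
quantization of a map on pairs $(u_1,u_2)\in\ell^2(\Lambda)^2$. So the trace is a positive
multiple of $\det(1+\mathsf M)$, where $\mathsf M$ is the product of these maps.

The free propagator acts as $e^{-ae}\oplus e^{ae}$ and preserves $\Re\langle u_1,u_2\rangle$. The factor
$1+zB_x^*$ adds $zu_2(x)$ to $u_1(x)$, and so increases this form by $\Re z\,|u_2(x)|^2$.
Likewise $1+wB_x$ increases it by $\Re w\,|u_1(x)|^2$. If all real parts are positive,
$\mathsf M$ strictly increases the form on every nonzero vector. So $-1$ is not an eigenvalue.

The interaction is inserted by applying $1+a\partial_z\partial_w$, with $a>0$, to each pair of
variables. This operation preserves the absence of zeros, as in \cite{LS}. Indeed, if
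$Z_{zw}\ne0$, then $\Re(Z_{zw}/Z_w)\ge0$ by the Gauss--Lucas theorem, and
$Z+aZ_{zw}=Z(z,w+aZ_{zw}/Z_w)$. \qed

\section{Nearest-neighbour hopping}

Let $e=-2\sum\cos k_i-\mu$. Condition (F1) holds if $|\mu|<2d$ and $\mu\notin2d+4\mathbb Z$. In the
variables $z_i=e^{ik_i}$ we have $-e=z_1+z_1^{-1}+F$, where $F$ has at least four terms. This
Laurent polynomial is irreducible. Otherwise $F^2-4$ would be a square $G^2$. Then $F\pm G$
would be units, and $F$ a sum of two monomials.

If $e(\cdot-\bq)$ vanishes on a subset of $\cF$ of positive measure, it vanishes on an open
piece of $\cF$ and is divisible by $e$. Comparing degrees, it is a constant multiple of $e$.
For $\mu\ne0$ the constant is one, and so $\bq=0$. This is (F2).

\begin{thebibliography}{99}
\small
\bibitem{BCS} J. Bardeen, L. N. Cooper, J. R. Schrieffer, Theory of superconductivity, Phys. Rev. 108 (1957) 1175.
\bibitem{BGM} G. Benfatto, A. Giuliani, V. Mastropietro, Fermi liquid behavior in the 2D Hubbard model at low temperatures, Ann. Henri Poincar\'e 7 (2006) 809.
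\bibitem{BB} J. Borcea, P. Br\"and\'en, The Lee--Yang and P\'olya--Schur programs I, Invent. Math. 177 (2009) 541.
\bibitem{BP} J.-B. Bru, W. de Siqueira Pedra, Non-cooperative equilibria of Fermi systems with long range interactions, Mem. Amer. Math. Soc. 224 (2013).
\bibitem{Chr} M. R. Christiansen, Hilbert--Schmidt estimates for fermionic 2-body operators, Commun. Math. Phys. 405 (2024).
\bibitem{DFG} F. C. De Vecchi, L. Fresta, M. Gubinelli, A stochastic analysis of subcritical Euclidean fermionic field theories, arXiv:2210.15047.
\bibitem{DMR} M. Disertori, J. Magnen, V. Rivasseau, Interacting Fermi liquid in three dimensions at finite temperature I, Ann. Henri Poincar\'e 2 (2001) 733.
\bibitem{DR} M. Disertori, V. Rivasseau, Interacting Fermi liquid in two dimensions at finite temperature I, II, Commun. Math. Phys. 215 (2000) 251, 291.
\bibitem{DLS} F. J. Dyson, E. H. Lieb, B. Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, J. Stat. Phys. 18 (1978) 335.
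\bibitem{FKT} J. Feldman, H. Kn\"orrer, E. Trubowitz, A two dimensional Fermi liquid, Part 1, Commun. Math. Phys. 247 (2004) 1.
\bibitem{FMRT} J. Feldman, J. Magnen, V. Rivasseau, E. Trubowitz, An infinite volume expansion for many fermion Green's functions, Helv. Phys. Acta 65 (1992) 679.
\bibitem{HS} C. Hainzl, R. Seiringer, The BCS functional of superconductivity and its mathematical properties, arXiv:1511.01995.
\bibitem{HO} M. B. Hastings, R. O'Donnell, Optimizing strongly interacting fermionic Hamiltonians, Proc. STOC 2022.
\bibitem{KMS} W. Kroschinsky, D. H. U. Marchetti, M. Salmhofer, The majorant method for the fermionic effective action, arXiv:2404.06099.
\bibitem{LS} E. H. Lieb, A. D. Sokal, A general Lee--Yang theorem for one-component and multicomponent ferromagnets, Commun. Math. Phys. 80 (1981) 153.
\bibitem{MR} J. Magnen, V. Rivasseau, A single scale infinite volume expansion for three-dimensional many fermion Green's functions, Math. Phys. Electron. J. 1 (1995).
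\bibitem{Mas} V. Mastropietro, Gap generation in the BCS model with finite range temporal interaction, arXiv:cond-mat/0507717.
\bibitem{New} C. M. Newman, Inequalities for Ising models and field theories which obey the Lee--Yang theorem, Commun. Math. Phys. 41 (1975) 1.
\bibitem{OS} P. Obernolte, M. Salmhofer, Integrating Polchinski's equation by convergent binary tree expansions, arXiv:2606.21644.
\bibitem{PS} W. de Siqueira Pedra, M. Salmhofer, Determinant bounds and the Matsubara UV problem of many-fermion systems, Commun. Math. Phys. 282 (2008) 797.
\bibitem{Pol} J. Polchinski, Renormalization and effective Lagrangians, Nucl. Phys. B 231 (1984) 269.
\bibitem{RMZT} C. Rayudu, T. Misawa, A. Zhao, J. Takahashi, Lee--Yang theorem for fermions, arXiv:2609.23942.
\bibitem{Riv} V. Rivasseau, Introduction to the renormalization group with applications to non-relativistic quantum electron gases, arXiv:1102.5117.
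\bibitem{Sal} M. Salmhofer, Dynamical adjustment of propagators in renormalization group flows, Ann. Phys. (Leipzig) 16 (2007) 171.
\bibitem{SW} M. Salmhofer, C. Wieczerkowski, Positivity and convergence in fermionic quantum field theory, J. Stat. Phys. 99 (2000) 557.
\end{thebibliography}

\end{document}
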